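\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[small]{titlesec}
\usepackage[margin=28mm]{geometry}

\newcommand{\drm}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cang}{\tilde\angle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ct}{ct}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Toponogov's theorem and Gromov's Betti number bound for compact manifolds with a Kato condition on the sectional curvature}
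\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Lower curvature bounds restrict the topology of a compact manifold, and one would like to know which restrictions survive when the bound holds only on average. For the Ricci curvature much is known. Let $\rho$ be its smallest eigenvalue. Gallot \cite{Gallot} estimated the heat kernel and the first Betti number when the negative part $\rho_-$ is small in $L^p$, $p>n/2$, and Petersen and Wei \cite{PW} proved volume comparison in this setting. Potential theory offers a weaker hypothesis. For $V\geq0$ and $\beta>0$ put
\[
k_\beta(V):=\Big\Vert\int_0^\beta P_tV\drm t\Big\Vert_\infty ,
\]
where $P_t=e^{-t\Delta}$ is the heat semigroup and $\Delta\geq0$. This number is at most the Kato constant $\int_0^\beta\Vert P_tV\Vert_\infty\drm t$ used in \cite{Rose}. Building on \cite{ZZ,RS}, Rose \cite{Rose} and Carron \cite{Carron} showed that a small Kato constant of $\rho_-$ gives a Li--Yau estimate and a bound on $b_1(M)$. Carron, Mondello and Tewodrose \cite{CMT} then found a bounded conformal change which turns this hypothesis into a lower bound on a weighted Ricci tensor.

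No such hypothesis on the Ricci curvature can bound all Betti numbers \cite{ShaYang}. The heat equation on forms does reach the higher real Betti numbers, but it needs information on the curvature operator, see \cite{Gallot,PWink}. The result one would like to extend is Gromov's theorem \cite{Gromov}: a lower bound on the \emph{sectional} curvature and an upper bound on the diameter control all Betti numbers over all fields. Its proof rests on Toponogov's theorem, a statement about individual geodesics, and an integral bound says nothing about the curvature along a given geodesic. Petersen, Shteingold and Wei \cite{PSW} extended the finiteness theorem of Grove and Petersen \cite{GP} to $L^p$-bounds by means of a volume estimate for tubes, which requires $p>n-1$; see also \cite{Chahine}. That theorem concerns manifolds with a lower volume bound. To our knowledge, Gromov's theorem has not been extended to an $L^p$-bound on the negative part of the sectional curvature for any finite $p$.

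Here we extend all three theorems. Let $\sigma(x)$ be the smallest sectional curvature at $x$, and suppose that
\begin{equation}\label{hyp}
k_\beta(\sigma_-^q)\leq\Lambda\qquad\text{for some }q>1 .
\end{equation}
Kato conditions on a power of $\rho_-$ appear in \cite{ZZ,Carron}. The exponent $q$ may be as close to $1$ as we like in every dimension, $\Lambda$ need not be small, and $M$ may be arbitrarily collapsed. We prove that Toponogov's angle comparison holds for \emph{every} hinge, up to an error bounded by a power of the length of its shorter side (Theorem~\ref{toponogov}). From this we obtain, for every field $\FF$,
\[
\sum_{k=0}^n b_k(M;\FF)\leq\exp\Big(C(n,q)\Big(1+\big(\beta^{-\frac12}+\Lambda^{\frac1{2q-2}}\big)\diam M\Big)\Big)
\]
(Theorem~\ref{betti}). If $\sigma\geq-\kappa^2$, the choice $\beta=\kappa^{-2}$ gives Gromov's bound $C^{1+\kappa\diam M}$. We also prove the Grove--Petersen theorem under \eqref{hyp}, and show that Gromov--Hausdorff limits are Alexandrov spaces when the Kato constants tend to zero (Theorems~\ref{finiteness} and~\ref{limits}). All these results apply to small $L^p$-bounds for every $p>n/2$ (Corollary~\ref{Lp}). For $n\geq3$, the Betti number bound and the finiteness theorem fail for $p=n/2$, and also for $q=1$ with $\Lambda$ a dimensional constant. We do not settle the case of $q=1$ and small $\Lambda$.

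The proof of the angle comparison has three steps. First we make a conformal change of the type used in \cite{CMT}, and show by a Calder\'on--Zygmund estimate that the negative sectional curvature of the new metric is small in $L^1$. Next, two applications of the segment inequality of Cheeger and Colding \cite{CC} give an approximate comparison for most hinges. We convert it into an inequality between the distances of four points, which passes to all quadruples and to the original metric. Finally we sum the errors over dyadic scales to reach the true angles. The topological consequences then follow by the critical point arguments of \cite{Gromov,GP}, which we carry out with the error term present.

\section{Angle comparison under a sectional curvature Kato condition}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\geq2$. We write $|xy|$ for the distance and $B(x,r)$ for open balls. We fix $q\in(1,2]$. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $n$ and $q$. Our hypothesis is
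\begin{equation}\label{K}
k_{\ell^2}(\sigma_-^q)\leq\ell^{2-2q}\tag{$K_\ell$}
\end{equation}
for some length $\ell>0$. It follows from \eqref{hyp} with $\ell=\min\{\beta^{1/2},\Lambda^{-1/(2q-2)}\}$. If all distances are multiplied by $\lambda$, it becomes $(K_{\lambda\ell})$. By Jensen's inequality, $(t^{-1}k_t(V^s))^{1/s}$ is non-decreasing in $s\geq1$, so the restriction $q\leq2$ loses nothing.

A \emph{hinge} at $x$ is a pair of minimizing geodesics from $x$ to points $y,z\neq x$. We write $\cang yxz$ for the corresponding angle of the Euclidean triangle with sides $|xy|,|xz|,|yz|$.

\begin{theorem}\label{toponogov}
Let $M$ satisfy \eqref{K} and put $\theta=\frac{q-1}{3q(3n+4)}$. The angle $\varphi$ of every hinge at $x$ with end points $y,z$ satisfies
\[
\cos\varphi\leq\cos\cang yxz+C\Big(\frac{\min\{|xy|,|xz|\}}{\ell}\Big)^{\theta}.
\]
\end{theorem}

The main step concerns distances at one fixed scale. For later use we allow a model curvature $K\in[-1,1]$. Let $\sn$ solve $\sn''+K\sn=0$, $\sn(0)=0$, $\sn'(0)=1$. Put $\cs=\sn'$ and $\md(t)=\int_0^t\sn$, so that $\cs=1-K\md$. Define
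\[
[y,z]_x:=\md|xy|+\md|xz|-K\md|xy|\,\md|xz|-\md|yz| .
\]
By the law of cosines, for small triangles this is $\sn|xy|\,\sn|xz|$ times the cosine of the comparison angle in curvature $K$. For $K=0$ it equals $\frac12(|xy|^2+|xz|^2-|yz|^2)$. The following is an approximate form of an inequality that Lang and Schroeder \cite{LS} and Sturm \cite{Sturm} proved in Alexandrov spaces.

\begin{proposition}\label{fourpoint}
Let $|K|\leq1$, $\epsilon>0$ and $k_1\big((K-\sigma)_+^q\big)\leq\epsilon^q$. For all $x,p_1,p_2,p_3\in M$ with $|xp_i|\leq\frac1{10}$ and all $\lambda_1,\lambda_2,\lambda_3\in[0,1]$,
\[
\sum_{i,j=1}^3\lambda_i\lambda_j[p_i,p_j]_x\geq-C\epsilon^{\frac1{3n+4}} .
\]
\end{proposition}

We need three lemmas. In the first two we assume that $V$ is a smooth positive function with
\begin{equation}\label{standing}
\sigma\geq K-V,\qquad |K|\leq1,\qquad k_1(V^q)\leq\epsilon^q,\qquad\epsilon\leq\frac1{4n^3}.
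\end{equation}
In particular $k_1(V)\leq\epsilon$. Let $G=(1+\Delta)^{-1}=\int_0^\infty e^{-t}P_t\drm t$. If $U$ is smooth and positive, splitting this integral into unit intervals gives $0<GU\leq2k_1(U)$. For Lipschitz $\phi$ we have
\[
\int\frac{U}{GU}\,\phi^2=\int\phi^2+\int\Big\langle\nabla GU,\nabla\frac{\phi^2}{GU}\Big\rangle\leq\int\big(\phi^2+|\nabla\phi|^2\big),
\]
and therefore
\begin{equation}\label{form}
\int U\phi^2\leq2k_1(U)\int\big(\phi^2+|\nabla\phi|^2\big).
\end{equation}

Part (b) of the first lemma is known under a pointwise lower Ricci bound \cite{CCT}. We prove it with the obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS}, which was used on manifolds in \cite{CJLL} and for Hessians in Gauss space in \cite{CCLZ}.

\begin{lemma}\label{CZ}
Assume \eqref{standing}.
\begin{enumerate}
\item[(a)] If $\chi$ is Lipschitz and $u$ is smooth near the support of $\chi$, then
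\[
\int\chi^2|\nabla^2u|^2\leq C\int\chi^2(\Delta u)^2+C\int\big(\chi^2+|\nabla\chi|^2\big)|\nabla u|^2 .
\]
\item[(b)] For every $f\in L^\infty(M)$ we have $\Vert\nabla^2Gf\Vert_q\leq C\Vert f\Vert_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Multiply Bochner's formula by $\chi^2$ and integrate by parts. As $\Ric\geq-(n-1)(1+V)$,
\begin{align*}
\int\chi^2|\nabla^2u|^2\leq{}&\int\Big(\chi^2(\Delta u)^2-2\chi\,\Delta u\,\langle\nabla\chi,\nabla u\rangle-2\chi\,\nabla^2u(\nabla\chi,\nabla u)\Big)\\
&+(n-1)\int(1+V)\chi^2|\nabla u|^2 .
\end{align*}
By \eqref{form} with $\phi=\chi|\nabla u|$,
\[
\int V\chi^2|\nabla u|^2\leq4\epsilon\int\chi^2|\nabla^2u|^2+4\epsilon\int\big(\chi^2+|\nabla\chi|^2\big)|\nabla u|^2 .
\]
Since $4(n-1)\epsilon\leq\frac14$, Young's inequality allows us to absorb the Hessian terms.

(b) Part (a) with $\chi=1$ gives $\Vert\nabla^2Gf\Vert_2\leq C\Vert f\Vert_2$. By Marcinkiewicz interpolation it remains to prove a weak $(1,1)$ bound, and we may take $f\geq0$. Given $\lambda>0$, let $z$ minimize
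\[
\int\Big(\tfrac12|\nabla z|^2+\tfrac12z^2-(f-\lambda)z\Big)
\]
among the non-negative functions in $W^{1,2}(M)$. By the regularity theory of the obstacle problem \cite[Chapter IV]{KS}, $z\in W^{2,s}$ for all $s<\infty$, and $(1+\Delta)z\geq f-\lambda$ with equality almost everywhere on $\Omega=\{z>0\}$. Outside $\Omega$ we have $\nabla^2z=0$ almost everywhere.

Thus $f_0:=f-(1+\Delta)z$ equals $\lambda$ on $\Omega$ and $f$ elsewhere, and $0\leq f_0\leq\lambda$. Moreover $\int f_0=\int f-\int z\leq\Vert f\Vert_1$. It follows that $\Vol\Omega\leq\Vert f\Vert_1/\lambda$ and $\Vert f_0\Vert_2^2\leq\lambda\Vert f\Vert_1$. Since $Gf=Gf_0+z$,
\[
\Vol\{|\nabla^2Gf|>\lambda\}\leq\Vol\Omega+\lambda^{-2}\Vert\nabla^2Gf_0\Vert_2^2\leq C\Vert f\Vert_1/\lambda .\qedhere
\]
\end{proof}

In the next lemma bars refer to a new metric $\bar g$. The $(n+1)$-dimensional Bakry--\'Emery tensor of a measure $\mu=e^{-\psi}\Vol_{\bar g}$ is $\overline{\Ric}+\bar\nabla^2\psi-d\psi\otimes d\psi$. Statement (a) is a variant of the main theorem of \cite{CMT}; what we add is (b).

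\begin{lemma}\label{conformal}
Assume \eqref{standing}. There is a smooth function $h$ with $0\leq h\leq4n\epsilon\leq\frac14$ such that $\bar g=e^{2h}g$ and $\mu=e^{2h}\Vol_g$ have the following properties.
\begin{enumerate}
\item[(a)] The $(n+1)$-dimensional Bakry--\'Emery tensor of $(M,\bar g,\mu)$ is at least $-n\bar g$.
\item[(b)] For every $x\in M$, $\ \int_{\bar B(x,1)}(K-\bar\sigma)_+\drm\mu\leq C\epsilon\,\mu(\bar B(x,1))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $w=GV$, so that $0<w\leq2\epsilon$, and $h=n^{-2}\log(1+2n^3w)$. Then $0\leq h\leq4n\epsilon$ and $2n^3w\leq1$. Using $\Delta w=V-w$, we find
\[
\nabla^2h=\frac{2n\nabla^2w}{1+2n^3w}-n^2\,dh\otimes dh,\qquad
\Delta h\geq nV-1+n^2|\nabla h|^2 .
\]
Here $\psi=(n-2)h$. The formulas for a conformal change show that the tensor in (a) equals
\[
\Ric+(\Delta h)g-(n-1)(n-2)\,dh\otimes dh\geq\big(-(n-1)(1+V)+nV-1\big)g\geq-n\bar g .
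\]
This proves (a). By weighted volume comparison \cite{Qian}, the density $A(t)$ of $\mu$ in polar coordinates of $\bar g$ has the property that
\begin{equation}\label{density}
A(t)/\sinh^nt\quad\text{is non-increasing along each ray up to its cut point.}
\end{equation}
Since $g\leq\bar g\leq2g$, this implies
\begin{equation}\label{doubling}
\frac{\mu(\bar B(x,R))}{\mu(\bar B(x,r))}+\frac{\Vol B(x,R)}{\Vol B(x,r)}\leq Ce^{CR}\Big(\frac Rr\Big)^{n+1}\qquad(0<r\leq R).
\end{equation}

For (b), let $e_1,e_2$ be $g$-orthonormal. The curvatures of the plane they span are related by
\[
e^{2h}\,\overline{\sec}=\sec-|\nabla h|^2-\sum_{i=1}^2\big(\nabla^2h(e_i,e_i)-dh(e_i)^2\big).
\]
Hence
\begin{equation}\label{newsec}
(K-\bar\sigma)_+\leq C\big(\epsilon+V+|\nabla w|^2+|\nabla^2w|\big).
\end{equation}
Write $B_j=B(x,j)$ and $v=\Vol B_4$. Let $\chi_j$ be a $1$-Lipschitz function with values in $[0,1]$ which is $1$ on $B_j$ and $0$ outside $B_{j+1}$. Inequality \eqref{form} with $U=V^q$ and $\phi=\chi_3$ gives
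\[
\int_{B_3}V^q\leq4\epsilon^qv,\qquad\text{and so}\qquad\int_{B_3}V\leq4\epsilon v .
\]
Testing $\Delta w\leq V$ against $\chi_2^2w$ gives
\[
\int_{B_2}|\nabla w|^2\leq2\int\chi_2^2wV+4\int w^2|\nabla\chi_2|^2\leq C\epsilon^2v .
\]
Split $w=w_1+w_2$ with $w_1=G(1_{B_3}V)$. By Lemma~\ref{CZ}(b), $\int|\nabla^2w_1|^q\leq C\epsilon^qv$. The function $w_2$ takes values in $[0,2\epsilon]$, and on $B_3$ it is a smooth solution of $\Delta w_2=-w_2$. As before $\int_{B_2}|\nabla w_2|^2\leq C\epsilon^2v$, and Lemma~\ref{CZ}(a) with $\chi_1$ gives $\int_{B_1}|\nabla^2w_2|^2\leq C\epsilon^2v$.

By H\"older's inequality, the integral of the right-hand side of \eqref{newsec} over $B_1$ is at most $C\epsilon v$. This proves (b), because $\bar B(x,1)\subset B_1$ and $v\leq C\mu(\bar B(x,1))$ by \eqref{doubling}.
\end{proof}

The third lemma holds on any closed manifold, and will be applied to $\bar g$. If $y\notin\Cut(x)$, let $\gamma_{xy}\colon[0,1]\to M$ be the minimizing geodesic from $x$ to $y$. For a Borel function $F\colon M\to[0,\infty]$ set
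\[
\cI F(x,y)=\int_0^1F(\gamma_{xy}(s))\drm s .
\]
With $W=(K-\sigma)_+$, define $a_p(z)=\cI W(p,z)$ for $z\notin\Cut(p)$, and $a_p=\infty$ on $\Cut(p)$.

\begin{lemma}\label{hinge}
Let $|K|\leq1$, and let $p,y\notin\Cut(x)\cup\{x\}$ have distance at most $\frac12$ from $x$. Let $\xi_p,\xi_y\in T_xM$ point towards $p,y$ and have lengths $\sn|xp|$, $\sn|xy|$. Then
\[
\langle\xi_p,\xi_y\rangle\leq[p,y]_x+\cI a_p(x,y).
\]
\end{lemma}
\begin{proof}
Let $d_p=|p\,\cdot|$ and $f=\md\circ\, d_p$. Let $z\notin\Cut(p)$ with $0<r=|pz|\leq1$, and let $e\in T_zM$ be a unit vector orthogonal to $\nabla d_p$. Apply the index lemma to the parallel extension of $e$ multiplied by $\sn t/\sn r$. This gives
\[
\nabla^2d_p(e,e)\leq\frac{\cs r}{\sn r}+\int_0^r\frac{\sn^2t}{\sn^2r}\,W(\gamma_{pz}(t/r))\drm t\leq\frac{\cs r}{\sn r}+r\,a_p(z).
\]
Therefore $\nabla^2f\leq(1-Kf+2a_p)g$ at $z$. This also holds at $z=p$.

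Let $\gamma\colon[0,L]\to M$ be the unit speed geodesic from $x$ to $y$, and put $u=f\circ\gamma$. We may assume that $\cI a_p(x,y)<\infty$. Then $\gamma(t)\notin\Cut(p)$ for almost every $t$. On a closed manifold $d_p^2$ is semiconcave, so $u$ is semiconcave, and $u''$ is a measure with non-positive singular part. Consequently
\[
u''+Ku\leq1+2a_p\circ\gamma
\]
as measures on $(0,L)$. The function $u$ is smooth near $0$, and $u'(0)\sn L=-\langle\xi_p,\xi_y\rangle$. Variation of constants yields
\[
\md|py|=u(L)\leq\md|xp|\,\cs L-\langle\xi_p,\xi_y\rangle+\md L+2\int_0^L\sn(L-t)\,a_p(\gamma(t))\drm t .
\]
The claim follows since $\cs L=1-K\md L$ and $2L\sn L\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fourpoint}]
The left-hand side is bounded, so we may assume that $\epsilon$ is small in terms of $n$. After doubling $\epsilon$, a smooth approximation $V>(K-\sigma)_+$ satisfies \eqref{standing}. Take $\bar g$ and $\mu$ from Lemma~\ref{conformal}. Passing to $\bar g$ changes the distances between our four points, and hence the brackets, by at most $C\epsilon$. For the rest of this proof all metric notions, including $W$ and $a_p$, refer to $\bar g$. In this metric $|xp_i|\leq\frac15$.

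We use the segment inequality \cite{CC} in the form
\begin{equation}\label{segment}
\iint_{B(x,r)^2}\cI F\drm\mu\drm\mu\leq C\mu(B(x,r))\int_{B(x,2r)}F\drm\mu\qquad(r\leq\tfrac12).
\end{equation}
To see it, fix $y\in B(x,r)$ and $s\in[\frac12,1]$. The map $z\mapsto\gamma_{yz}(s)$ sends $B(x,r)\setminus\Cut(y)$ injectively into $B(x,2r)$, and its Jacobian with respect to $\mu$ is at least $c$ by \eqref{density}. For $s\leq\frac12$ exchange $y$ and $z$.

Let $B=B(x,\frac14)$. We apply \eqref{segment} first to $F=a_p$ and then to $F=W$. With Lemma~\ref{conformal}(b) and \eqref{doubling} we get
\begin{align*}
\int_B\iint_{B^2}\cI a_p\drm\mu\drm\mu\drm\mu(p)
&\leq C\mu(B)\iint_{B(x,1/2)^2}\cI W\drm\mu\drm\mu\\
&\leq C\mu(B)^2\int_{B(x,1)}W\drm\mu\leq C\epsilon\,\mu(B)^3 .
\end{align*}
Put $\delta=\epsilon^{1/(3n+4)}$, which we may take to be at most $\frac1{20}$. The balls $B(x,\delta)$ and $B(p_i,\delta)$ lie in $B$ and have measure at least $c\delta^{n+1}\mu(B)$. Choose points $x'$ and $p_i'$ in them independently, according to the normalized restrictions of $\mu$. Almost surely $p_i'\notin\Cut(x')\cup\{x'\}$. The expectation of $\sum_{i\neq j}\cI a_{p_i'}(x',p_j')$ is at most $C\epsilon\delta^{-3n-3}=C\delta$. Fix a choice for which this sum is at most $C\delta$.

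Since $|\xi_{p_i'}|^2=[p_i',p_i']_{x'}$, Lemma~\ref{hinge} at $x'$ gives
\[
0\leq\Big|\sum_i\lambda_i\xi_{p_i'}\Big|^2\leq\sum_{i,j}\lambda_i\lambda_j[p_i',p_j']_{x'}+C\delta .
\]
Returning to the points $x,p_i$ changes each bracket by at most $C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{toponogov}]
By scaling let $\ell=1$. Take $K=0$ and $\eta=3\theta$. If distances are divided by $r\leq1$, the hypothesis of Proposition~\ref{fourpoint} holds with $\epsilon=r^{2-2/q}$, and $\epsilon^{1/(3n+4)}=r^{2\eta}$. Scaling back and renaming $r$, we obtain
\begin{equation}\label{allscales}
\sum_{i,j}\lambda_i\lambda_j[p_i,p_j]_m\geq-Cr^{2+2\eta}\qquad\text{whenever }|mp_i|\leq r,\ \lambda_i\in[0,1].
\end{equation}
This holds for all $r>0$, since it is trivial for $r\geq\frac1{10}$.

Let $m$ be a midpoint of $p_1$ and $p_2$, so that $[p_1,p_1]_m=[p_2,p_2]_m=-[p_1,p_2]_m$. For $r\leq1$ take $\lambda_1=\lambda_2=1$ and $\lambda_3=r^\eta$. Then \eqref{allscales} gives $[p_1,p_3]_m+[p_2,p_3]_m\geq-Cr^{2+\eta}$, that is,
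\begin{equation}\label{median}
|p_1p_3|^2+|p_2p_3|^2\leq2|mp_3|^2+\tfrac12|p_1p_2|^2+Cr^{2+\eta}.
\end{equation}
For $r>1$ this is again trivial.

Let $\gamma_1,\gamma_2$ be the sides of the hinge, parametrized by arc length, and put
\[
Q(s,t)=\frac{s^2+t^2-|\gamma_1(s)\gamma_2(t)|^2}{2st}.
\]
Use \eqref{median} with $p_1=x$, $p_2=\gamma_2(t)$, $m=\gamma_2(t/2)$, $p_3=\gamma_1(s)$ and $r=s+t$. It becomes
\[
Q(s,t/2)\leq Q(s,t)+C\,\frac{(s+t)^{2+\eta}}{st}.
\]
The same argument halves the first variable, so $Q(s/2,t/2)$ obeys the same bound with a larger $C$. Now iterate. The errors form a geometric series with ratio $2^{-\eta}$, and $Q(2^{-j}s,2^{-j}t)\to\cos\varphi$ because $g$ is smooth. Hence
\begin{equation}\label{fat}
\cos\varphi\leq Q(s,t)+Cs^{1+\eta}/t\qquad(t\leq s).
\end{equation}

From now on let $s\geq t$ be the lengths of the two sides. We may assume $t\leq1$. Put $s_0=t^{1-\theta}\geq t$. Then $s_0^{1+\eta}/t=t^{2\theta-3\theta^2}\leq t^\theta$, so \eqref{fat} proves the theorem if $s\leq s_0$.

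Suppose that $s>s_0$. By the triangle inequality, $b(\tau)=\tau-|\gamma_1(\tau)\gamma_2(t)|$ is non-decreasing and $|b|\leq t$. Moreover
\[
Q(\tau,t)=\frac{b(\tau)}t+\frac{t^2-b(\tau)^2}{2\tau t}.
\]
It follows that $Q(s_0,t)\leq b(s)/t+t/(2s_0)\leq Q(s,t)+t^\theta$. Applying \eqref{fat} to $(s_0,t)$ completes the proof.
\end{proof}

\section{Limit spaces and finiteness of topological types}
Proposition~\ref{fourpoint} involves only distances, so it passes to limits, collapsed or not.

\begin{theorem}\label{limits}
Let $K\in\RR$ and $\beta>0$. Let $M_j$ be pointed closed $n$-manifolds on which $k_\beta\big((K-\sigma)_+^q\big)\to0$. Then the sequence is precompact in the pointed Gromov--Hausdorff topology, and every limit is an Alexandrov space of curvature at least $K$.
\end{theorem}
\begin{proof}
After a fixed rescaling, $\beta\geq1$ and $|K|\leq1$. For large $j$ we have \eqref{doubling}, which gives precompactness. A limit is a proper geodesic space. Let $x,p_1,p_2,p_3$ be points of it with $0<|xp_i|<\frac1{10}$, and let $\alpha_{ik}$ be the comparison angles at $x$ in curvature $K$. By Proposition~\ref{fourpoint} and homogeneity,
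\[
\sum_{i,k}\lambda_i\lambda_k\cos\alpha_{ik}\geq0\qquad\text{for all }\lambda_i\geq0 .
\]
Suppose that $\alpha_{12}+\alpha_{23}+\alpha_{31}>2\pi$. Shrink these three angles by a common factor until their sum is $2\pi$. The new angles lie in $(0,\pi)$. They are the angles between unit vectors $e_1,e_2,e_3\in\RR^2$ which satisfy $\sum\lambda_ie_i=0$ for some $\lambda_i>0$. Then $\sum\lambda_i\lambda_k\cos\alpha_{ik}<|\sum\lambda_ie_i|^2=0$, a contradiction. Thus the four point condition which defines curvature at least $K$ in \cite{BGP} holds locally.
\end{proof}

In the proofs of Theorems~\ref{finiteness} and~\ref{betti} we rescale $M$ so that $\ell$ equals a large constant $\ell_0(n,q)$, and call $M$ \emph{normalized}. We choose $\ell_0$ so that three things hold. First, the error term in Theorem~\ref{toponogov} is at most $\frac1{12}\min\{|xy|,|xz|\}^\theta$. Second, \eqref{standing} holds with $K=0$ for some $V$, so that \eqref{doubling} is available. Third,
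\begin{equation}\label{BG}
R^{-n}\Vol B(x,R)\leq Cr^{-n}\Vol B(x,r)\qquad(0<r\leq R\leq1).
\end{equation}
For the third we use \cite[Proposition 4.1]{CMT}: if $3(n-2)k_1(\rho_-)<1$, $R\leq1$ and $r\leq\frac34R$, then
\[
\frac{\Vol B(x,R)}{\Vol B(x,r)}\leq\Big(\frac Rr\Big)^n\exp\Big(C(n)\int_r^Rk_{s^2}(\rho_-)\frac{\mathrm ds}s\Big).
\]
This gives \eqref{BG}, because Jensen's inequality yields $k_t(\rho_-)\leq(n-1)(t/\ell^2)^{1-1/q}$ for $t\leq\ell^2$.

We also record a fact from plane geometry. If $x,y,z$ are distinct, $|xy|\leq|xz|$ and $\delta\geq0$, then
\begin{equation}\label{plane}
\cos\cang xyz\geq-\delta\quad\Longrightarrow\quad\cos\cang yxz\leq\frac{|xy|}{|xz|}+2\delta .
\end{equation}
Indeed, $|xy|=|xz|\cos\cang yxz+|yz|\cos\cang xyz$ and $|yz|\leq2|xz|$.

\begin{theorem}\label{finiteness}
Let $\ell,D,v>0$. The closed $n$-manifolds which satisfy \eqref{K}, $\diam M\leq D$ and $\Vol M\geq v$ have finitely many homotopy types. If $n\geq5$, they have finitely many diffeomorphism types.
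\end{theorem}
\begin{proof}
We adapt the argument of \cite{GP}. Let $M$ be normalized. By \eqref{doubling} and \eqref{BG} there is $v_0>0$, depending only on $n,q,\ell,D,v$, such that
\begin{equation}\label{ahlfors}
v_0r^n\leq\Vol B(x,r)\leq Cr^n\qquad(r\leq1).
\end{equation}
Let $\alpha\in(0,\frac12)$ be small, to be fixed in terms of $n,q,v_0$. Put $r=\alpha^{2/\theta}$ and $s_0=\alpha^2r$. For hinges with a side of length at most $r$, the error in Theorem~\ref{toponogov} is at most $\alpha^2$.

\emph{Claim.} If $0<|pp'|<s_0$, then at one of the two points there is a unit vector $e$ such that $\langle e,u\rangle>\alpha$ for the initial direction $u$ of every minimizing geodesic to the other point.

Suppose this fails at both points. Let $U\subset T_pM$ be the compact set of directions towards $p'$. The point of the convex hull of $U$ nearest to $0$ has length at most $\alpha$, since otherwise its direction could serve as $e$. By Carath\'eodory's theorem there is a convex combination of vectors $u_i\in U$ with
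\[
\Big|\sum_{i=0}^n\lambda_iu_i\Big|\leq\alpha,\qquad\lambda_0\geq\frac1{n+1}.
\]
For $x\in B(p,r)$ choose $\zeta_x\in T_pM$ with $\exp_p\zeta_x=x$ and $|\zeta_x|=|px|$. Suppose that $|px|\geq\alpha r$. The failure of the claim at $p'$, tested on the negative of a direction towards $x$, gives a hinge at $p'$ with end points $p,x$ and cosine at least $-\alpha$. Thus $\cos\cang pp'x\geq-2\alpha$, and \eqref{plane} gives $\cos\cang p'px\leq5\alpha$. By Theorem~\ref{toponogov} at $p$, we have $\langle u,\zeta_x\rangle\leq6\alpha r$ for all $u\in U$. The convex combination now shows that
\[
|\langle u_0,\zeta_x\rangle|\leq7(n+1)\alpha r .
\]
This is trivially true for $|px|<\alpha r$ as well. Hence the vectors $\zeta_x$ can be covered by $C\alpha^{1-n}$ sets of diameter $\alpha r$. Theorem~\ref{toponogov} also gives
\[
|xy|^2\leq|\zeta_x-\zeta_y|^2+2\alpha^2r^2\qquad(x,y\in B(p,r)).
\]
So $B(p,r)$ is covered by $C\alpha^{1-n}$ balls of radius $2\alpha r$, and \eqref{ahlfors} gives $v_0\leq C\alpha$. We fix $\alpha$ so small that this is false. The claim follows.

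On $\{(p,p'):0<|pp'|<s_0\}\subset M\times M$ consider the following condition on a tangent vector $X$: we have $\langle X,(u,u')\rangle>\alpha$ whenever $u,u'$ are the inward directions at the two ends of a minimizing geodesic between $p$ and $p'$. The condition is convex. It is open, since limits of minimizing geodesics are minimizing. By the claim and a partition of unity, it is satisfied by a smooth vector field with $|X|\leq1$.

By the first variation formula, the distance decreases at rate at least $\alpha$ along $X$. The flow line from $(p,p')$ therefore reaches the diagonal within time and length $|pp'|/\alpha$. This bound also shows that the flow, stopped on the diagonal, is continuous. The two components of a flow line form a path from $p$ to $p'$ of length at most $2|pp'|/\alpha$, depending continuously on $(p,p')$. Thus for $s\leq s_0$ every ball $B(p,s)$ is contractible in $B(p,2s/\alpha)$.

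By \eqref{doubling} our class is Gromov--Hausdorff precompact. A precompact class of closed $n$-manifolds with a common local contractibility function contains finitely many homotopy types \cite{Petersen}, and for $n\geq5$ finitely many homeomorphism types \cite{GPW,Ferry}. A closed topological manifold of dimension at least $5$ has finitely many smooth structures up to diffeomorphism \cite{KiSi}.
\end{proof}

\section{Bounds on all Betti numbers}
We now drop the assumption on the volume. Homology is taken with coefficients in an arbitrary field $\FF$.

\begin{theorem}\label{betti}
There is a constant $C=C(n,q)$ such that every closed $n$-manifold with \eqref{K} satisfies
\[
\sum_{k=0}^nb_k(M;\FF)\leq\exp\Big(C\Big(1+\frac{\diam M}\ell\Big)\Big).
\]
\end{theorem}

The scheme of the proof is Gromov's \cite{Gromov}, see also \cite{Cheeger}. A point $y\neq x$ is \emph{critical for $x$} if every non-zero vector at $y$ makes an angle at most $\pi/2$ with some minimizing geodesic from $y$ to $x$. If no such $y$ has $r_1\leq|xy|\leq r_2$, where $0<r_1<r_2$, then $B(x,r_2)$ can be deformed within itself into $B(x,r_1)$. This is the isotopy lemma of \cite{GS}, and it needs no curvature assumption. Call $y_1,\dots,y_k$ a \emph{chain of length $k$ for $x$} if these points are critical for $x$, $|xy_{i+1}|\geq2|xy_i|$ for all $i$, and $|xy_k|\leq1$.

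\begin{lemma}\label{chains}
If $M$ is normalized, the length of a chain is at most a constant $k_0(n)$.
\end{lemma}
\begin{proof}
Let $i<j$. Since $y_i$ is critical, there is a hinge at $y_i$ with end points $x,y_j$ and angle at most $\pi/2$. Theorem~\ref{toponogov} gives $\cos\cang xy_iy_j\geq-\frac1{12}$, and \eqref{plane} gives $\cos\cang y_ixy_j\leq\frac23$. By Theorem~\ref{toponogov} at $x$, directions towards $y_i$ and $y_j$ have inner product at most $\frac34$. The number of unit vectors in $\RR^n$ with this property is bounded in terms of $n$.
\end{proof}

For $A\subset A'$ let $\rk(A,A')$ be the rank of $H_*(A)\to H_*(A')$. The \emph{content} of a ball is $\ct(p,r)=\rk(B(p,r),B(p,5r))$.

\begin{lemma}\label{cover}
Let $M$ be normalized, let $0<s\leq10^{-n}$, and let $p_1,\dots,p_m$ be $s$-separated. Put $U^j=\bigcup_iB(p_i,10^js)$. Then
\[
\rk(U^0,U^{n+1})\leq Cm\max\{\ct(p_i,10^js):1\leq i\leq m,\ 0\leq j\leq n\}.
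\]
\end{lemma}
\begin{proof}
Write $B_I^j=\bigcap_{i\in I}B(p_i,10^js)$. Gromov's covering inequality states that
\begin{equation}\label{MV}
\rk(U^0,U^{n+1})\leq\sum_{j=0}^n\ \sum_{1\leq|I|\leq n+1}\rk(B_I^j,B_I^{j+1}).
\end{equation}
We recall the reason. For $k\leq n$, the Mayer--Vietoris spectral sequence gives a filtration $0=F_{-1}\subset\dots\subset F_k=H_k(U^j)$, natural in $j$, in which $F_a/F_{a-1}$ is a subquotient of $\bigoplus_{|I|=a+1}H_{k-a}(B_I^j)$. So for $j\leq k$ the inclusion $U^j\subset U^{j+1}$ maps a subspace of $F_{k-j}$ of codimension at most $\sum_{|I|=k-j+1}\rk(B_I^j,B_I^{j+1})$ into $F_{k-j-1}$. Composing these maps for $j=0,\dots,k$ and summing over $k$ gives \eqref{MV}.

If $B_I^j\neq\emptyset$ and $i\in I$, then
\[
B_I^j\subset B(p_i,10^js)\subset B(p_i,5\cdot10^js)\subset B_I^{j+1},
\]
so the corresponding term is at most $\ct(p_i,10^js)$. By \eqref{doubling}, at most $Cm$ of the sets $B_I^j$ in \eqref{MV} are non-empty.
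\end{proof}

\begin{proof}[Proof of Theorem~\ref{betti}]
Let $M$ be normalized. We consider pairs $(p,r)$ with $r\leq\frac1{10}$. Say that $(p,r)$ has \emph{depth $k$} if every $x\in B(p,5r)$ has a chain $y_1,\dots,y_k$ with $|xy_1|\geq6r$. Every pair has depth $0$. Let $c_k$ be the supremum of $\ct(p,r)$ over the pairs of depth $k$, and $c_k=1$ if there is none. By Lemma~\ref{chains}, $c_{k_0+1}=1$. We show that
\begin{equation}\label{induction}
c_k\leq Cc_{k+1}.
\end{equation}

Let $(p,r)$ have depth $k$. Suppose that some $x\in B(p,2r)$ has no critical point $y$ with $r/2\leq|xy|\leq3r$. We have $B(p,r)\subset B(x,3r)\subset B(p,5r)$, and $H_*(B(x,r/2))\to H_*(B(x,3r))$ is onto by the isotopy lemma. Hence
\[
\ct(p,r)\leq\rk\big(B(x,r/2),B(p,5r)\big)\leq\ct(x,r/2).
\]
The pair $(x,r/2)$ has depth $k$ as well. We replace $(p,r)$ by it and repeat as long as possible. If the process never stops, $5r$ falls below the injectivity radius, and the original content was $1$.

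Otherwise we reach a pair $(p,r)$ such that every $x\in B(p,2r)$ has a critical point $y$ with $r/2\leq|xy|\leq3r$. Putting $y$ in front of the given chain for $x$ produces a chain of length $k+1$. Thus every pair $(p',r')$ with $p'\in B(p,r)$ and $r'\leq r/12$ has depth $k+1$. Apply Lemma~\ref{cover} to a maximal $s$-separated subset of $B(p,r)$, where $s=10^{-n}r/12$. Then $m\leq C$ by \eqref{doubling}, and $B(p,r)\subset U^0\subset U^{n+1}\subset B(p,5r)$. Therefore $\ct(p,r)\leq Cc_{k+1}$, which proves \eqref{induction}.

It follows that $c_0\leq C$. Finally apply Lemma~\ref{cover} to a maximal $10^{-n-1}$-separated subset of $M$. Here $U^0=M$, and $m\leq Ce^{C\diam M}$ by \eqref{doubling}. Undoing the normalization gives the theorem.
\end{proof}

We turn to $L^p$-bounds. In the next corollary and its proof, constants depend on $n,p,K,D$.

\begin{corollary}\label{Lp}
Let $p>n/2$, $K\in\RR$ and $D>0$. There are $\epsilon,C>0$ such that every closed $n$-manifold with
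\[
\diam M\leq D,\qquad E(M):=\frac1{\Vol M}\int_M(K-\sigma)_+^p\leq\epsilon
\]
has total Betti number at most $C$ over every field. These manifolds satisfy \eqref{K} with a common $q$ and $\ell$, so Theorems~\ref{toponogov} and~\ref{finiteness} apply to them. If $\diam M_j\leq D$ and $E(M_j)\to0$, the conclusion of Theorem~\ref{limits} holds.
\end{corollary}
\begin{proof}
Put $W=(K-\sigma)_+$. Fix $s\in(n/2,p)$ and $1<q<\min\{2,p/s\}$. Gallot \cite{Gallot} proved the following, see also \cite{RS}. If $\lambda>0$, $\diam M\leq D$, and the mean value of $(\rho_--\lambda)_+^s$ is small in terms of $n,s,\lambda,D$, then the heat kernel is at most $C(n,s,\lambda,D)\,t^{-s}/\Vol M$ for $t\leq1$. Since $\rho_-\leq(n-1)(|K|+W)$, this applies when $\epsilon$ is small. By Jensen's inequality,
\[
P_t(W^q)\leq\big(P_t(W^p)\big)^{q/p}\leq CE(M)^{q/p}\,t^{-sq/p}\qquad(t\leq1).
\]
As $sq<p$, we get $k_1(W^q)\leq CE(M)^{q/p}$. Since $\sigma_-\leq|K|+W$, we also get $k_1(\sigma_-^q)\leq C$. All assertions follow.
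\end{proof}

Neither range of exponents can be enlarged. The examples are small necks of a familiar kind; compare \cite{Gallot,Aubry} for the Ricci curvature.

\begin{proposition}\label{sharp}
Let $n\geq3$. There is a constant $\Lambda(n)$ with the following property. For every $m\geq1$ and $\epsilon>0$, the connected sum $M_m$ of $T^n$ and $m$ copies of $\RR P^n$ carries two metrics with $\diam M_m\leq\sqrt n$ and $\frac12\leq\Vol M_m\leq2$, one with $\int\sigma_-^{n/2}\leq\epsilon$ and one with $k_1(\sigma_-)\leq\Lambda(n)$. On the other hand, $b_1(M_m;\mathbb Z/2)=n+m$.
\end{proposition}
\begin{proof}
Given $\delta>0$, choose a smooth function $\Phi$ with $\Phi(0)=0$, $\Phi'(0)>0$, $0\leq\Phi'\leq\delta$ and $\Phi=1$ near $+\infty$. Let $f$ solve $2ff''=\Phi'(\log f)$ with $f(0)=1$ and $f'(0)=0$. Then $f$ is even and convex, $(f')^2=\Phi(\log f)\leq1$, and $f'(r)=1$ for large $r$.

Let $N$ be the quotient of $(\RR\times S^{n-1},dr^2+f^2g_{S^{n-1}})$ by $(r,\omega)\mapsto(-r,-\omega)$. It is a punctured $\RR P^n$, and outside a compact set it is isometric to the exterior of a Euclidean ball. Its curvature operator has the eigenvalues $-f''/f$ and $(1-(f')^2)/f^2\geq0$, so $\sigma_-=f''/f$. Fix $m$ disjoint small balls in $\RR^n/\mathbb Z^n$ and insert in each a copy of $N$ scaled by a factor $\tau$. For small $\tau$ this gives a metric on $M_m$ with the required diameter and volume.

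The integral of $\sigma_-^{n/2}$ is scale invariant, so it equals
\[
m\Vol(S^{n-1})\int_0^\infty(ff'')^{\frac n2-1}f''\drm r\leq m\Vol(S^{n-1})\,\delta^{\frac n2-1}.
\]
A small $\delta$ gives the first metric.

For the second, fix one function $\Phi$ with $\delta=1$. The function
\[
\phi(r)=\int_{|r|}^\infty f(s)^{1-n}\int_0^sf^{n-2}f''\drm t\drm s
\]
on $N$ is smooth, positive and bounded, and $\Delta\phi=\sigma_-$. Scaling preserves this equation and the supremum of $\phi$. On the Euclidean end of the scaled copy, $\phi$ is a fixed multiple of $\tau^{n-2}|x|^{2-n}$. In each of the $m$ balls, cut $\phi$ off in an annulus independent of $\tau$. For small $\tau$, the sum $\Psi$ of these functions satisfies $0\leq\Psi\leq\sup\phi$ and $\Delta\Psi\geq\sigma_--1$. Hence
\[
\int_0^1P_t\sigma_-\drm t\leq1+\Psi-P_1\Psi\leq1+\sup\phi=:\Lambda(n).\qedhere
\]
\end{proof}

It remains open whether a sufficiently small value of $k_\beta(\sigma_-)$ bounds the Betti numbers. Our argument uses $q>1$ both in Lemma~\ref{CZ}(b) and to make the errors summable over scales.

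\end{document}
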